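\documentclass[12pt]{amsart}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\newenvironment{pf}{\noindent {\bf Proof:}}{{\qed}\medskip}

\newcommand{\df}{:=}
\newcommand{\Rrr}{{\mathbb R}}
\newcommand{\iv}{{\mathcal I}}
\newcommand{\sh}{{\mathcal L}}
\newcommand{\fl}{{\mathcal F}}
\newcommand{\1}{\hat{1}}
\newcommand{\0}{\hat{0}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Small Faces of Polytopes]{Small faces in polytopes of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every convex polytope of dimension at least $k(k+1)/2$ is shown to have a
$k$-dimensional face whose number of vertices is bounded in terms of $k$
alone. This proves a conjecture of Perles and Kalai. In fact, a fixed
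proportion of all flags pass through such faces. Furthermore, we prove
that the number of flags of a $5$-polytope is linear in its number of
faces, which answers a question of B\'ar\'any in that dimension. It
follows that small $3$-faces are forced exactly from dimension $5$ on.
\end{abstract}

\maketitle

\section*{Introduction}
One of the oldest uses of a linear relation among face numbers is to show
that a small face must occur: by Euler's formula, every $3$-polytope has a
$2$-face with at most five sides. Perles and Kalai conjectured that the
same happens in all dimensions. That is, for every $k$ there should be a
bound $n(k)$ such that every convex polytope of sufficiently large
dimension has a $k$-face with at most $n(k)$ vertices. Equivalently, some
finite list of combinatorial types of $k$-faces should be unavoidable.
(See \cite{Kalai-faces,MKK} and the survey \cite{Kalai-survey}.)

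For simple polytopes this follows from a theorem of Nikulin
\cite{Nikulin}, which bounds the size of the average $k$-face in dimension
$2k-1$ and above. Much less has been known about general polytopes. Kalai
\cite{Kalai-faces} found a triangle or a quadrilateral in every
$5$-polytope. Meisinger, Kleinschmidt and Kalai \cite{MKK} showed that a
rational polytope of dimension at least $9$ has a $3$-face with fewer than
$78$ vertices or fewer than $78$ facets; rationality became unnecessary
with the work of Karu \cite{Karu}. Their proof is a computer search through
convolutions of known flag inequalities, a method taken up again recently
by De Loera, Fang, Guo, Lu and Zheng \cite{DFGLZ}. To our knowledge, no case
with $k\geq 4$ had been settled.

In this paper we prove the conjecture for all $k$. Dimension
$\binom{k+1}{2}$ suffices, and one may take
$n(k)=(k+1)^{k(k+1)/2}$. No computer calculation is involved.

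The proof can be pictured through the view of flag numbers
introduced by Billera and Hetyei \cite{Billera-Hetyei}. They attach to
each maximal chain of a graded poset a system of intervals of ranks, so
that the flag number $f_S$ counts the chains whose system is blocked by
$S$. If all $k$-faces are large, then almost every chain has an interval
within the first $k$ ranks. Our task is therefore to move a blocking set
out of these ranks while it continues to block a fixed proportion of the
chains. The main ingredient makes such moves possible. It is an
inequality between consecutive face numbers of an arbitrary polytope,
derived from Karu's hard Lefschetz theorem, and it lets an element of $S$
step to the right whenever the gap before it is no longer than the gap
after it. The process can stop only when the gaps strictly decrease. In
dimension $\binom{k+1}{2}$ this forces the first gap to exceed $k$.

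A related question of B\'ar\'any asks whether the number of flags of a
$d$-polytope with $N$ faces is at most $c_dN$. Bondarenko and Poliakova
\cite{Bondarenko-Poliakova} give a polynomial bound of degree independent
of $d$. They note that the answer is positive for $d\leq 4$, and obtain
$O(N^{4/3})$ for $d=5$. In Section \ref{S_five} we prove the linear bound
for $d=5$. In Section \ref{S_threshold} we use it to lower the dimension in
our main theorem by one, which gives the exact answer for $3$-faces.

\section{Preliminaries}
We fix notation and state the results that we take from the literature.

\subsection{Flags in polytopes}
The faces of a $d$-polytope $P$, including the empty face $\0$ and the
face $\1=P$, form a graded lattice. We index faces by rank, so that a face
of dimension $k$ has rank $k+1$, and we call $d+1$ the {\em rank} of $P$.
Each interval $[x,y]$ with $x<y$ is again the face lattice of a polytope,
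and so is the dual lattice.

A {\em flag} is a maximal chain $\0=x_0<x_1<\cdots<x_{d+1}=\1$. We write
$\fl(P)$ for the number of flags. A polytope of rank $r$ has at least $r!$
flags. For $S\subseteq[1,d]$, let $f_S(P)$ be the number of chains whose
set of ranks is $S$; thus $\fl(P)=f_{[1,d]}(P)$. For $0\leq i\leq d+1$ we
let $f_i(P)$ be the number of faces of {\em rank} $i$, so that
$f_0=f_{d+1}=1$.

\subsection{Gaps and convolution}
It will be convenient to describe a set of ranks by its gaps.

\begin{definition}
Let $a_1,\ldots,a_m$ be nonnegative integers whose sum is the rank of $P$.
We denote by $f[a_1,\ldots,a_m]$ the number of sequences of faces
$\0=y_0\leq y_1\leq\cdots\leq y_m=\1$ with
$\rank(y_i)-\rank(y_{i-1})=a_i$ for all $i$.
\end{definition}

Terms equal to zero may be deleted. If all terms are positive, this number
is $f_S$ for $S=\{a_1,a_1+a_2,\ldots,a_1+\cdots+a_{m-1}\}$. We write $1^m$
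for a string of $m$ ones. Concatenation of gap sequences is the convolution
of Kalai \cite{Kalai-basis}, and we need it in the following form.

\begin{lemma}
\label{L_conv}
Let $\beta$ and $\gamma$ be sequences with the same sum $r\geq1$. If
$f[\beta]\leq c\cdot f[\gamma]$ holds for all polytopes of rank $r$, then
for all sequences $\alpha$ and $\omega$ the inequality
$$f[\alpha,\beta,\omega]\leq c\cdot f[\alpha,\gamma,\omega]$$
holds for all polytopes of the appropriate rank.
\end{lemma}
\begin{pf}
Fix the faces prescribed by $\alpha$ and by $\omega$. They leave an
interval of rank $r$, to which the hypothesis applies. Now sum over all
choices.
\end{pf}

\subsection{Blockers and the partition of the flags}
Number the faces of each rank of a $d$-polytope $P$ arbitrarily. Given a
flag $C=\{x_0<\cdots<x_{d+1}\}$ and $i\in[1,d]$, let $\psi(C,i)$ be the
largest $j\geq i$ for which $x_i$ is the first atom of $[x_{i-1},x_j]$. The
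{\em interval system} of $C$ is
$$\iv_C\df\{[i,\psi(C,i)]\::\: i\in[1,d],\ \psi(C,i)\leq d\}.$$
We say that $S\subseteq[1,d]$ {\em blocks} $C$ if it meets every member of
$\iv_C$. The following is established, for all graded posets, in the proof
of the main theorem of \cite{Billera-Hetyei}.

\begin{proposition}[Billera and Hetyei]
\label{P_BH}
Each chain with rank set $S$ lies in exactly one flag blocked by $S$. In
particular, $S$ blocks exactly $f_S(P)$ flags.
\end{proposition}

\subsection{Intersection cohomology of a cone}
Let $\sigma$ be a pointed polyhedral cone of dimension $r\geq1$ in
$\Rrr^r$. Let $A$ be the ring of polynomial functions on $\Rrr^r$, with the
linear forms in degree $1$. (Our references put them in degree $2$.) For a
face $\tau$ of $\sigma$, let $\tau^{\perp}$ be the space of linear forms
vanishing on $\tau$, and put $A_\tau\df A/(\tau^{\perp})$.

The faces of $\sigma$ form a finite topological space whose open sets are
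the subfans. This space carries the intersection cohomology sheaf $\sh$ of
Barthel, Brasselet, Fieseler and Kaup \cite{BBFK} and of Bressler and Lunts
\cite{Bressler-Lunts}, which is a sheaf of graded $A$-modules. We write
$\sh(\tau)$ for its sections over the fan of all faces of $\tau$, and
$\sh(\tau,\partial\tau)$ for the submodule of those that vanish on the fan
of proper faces. For $\tau=\{0\}$ both modules are $\Rrr$, in degree $0$.

\begin{proposition}[\cite{BBFK,Bressler-Lunts,Karu}]
\label{P_IH}
The sheaf $\sh$ has the following properties.
\begin{enumerate}
\item[(i)] For subfans $\Sigma'\subseteq\Sigma$, the restriction
$\sh(\Sigma)\longrightarrow\sh(\Sigma')$ is onto.
\item[(ii)] For each face $\tau\neq\{0\}$, the module $\sh(\tau)$ is free of
finite rank over $A_\tau$. Its generators have degrees $i$ with
$0\leq i<\frac12\dim\tau$, and exactly one has degree $0$.
\item[(iii)] The module $\sh(\tau,\partial\tau)$ is free over $A_\tau$. For
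each $i$, it has as many generators of degree $\dim\tau-i$ as $\sh(\tau)$
has of degree $i$.
\end{enumerate}
\end{proposition}

Statement (i) is the flabbiness of $\sh$, and (iii) is Poincar\'e duality
for a single cone. The upper bound on the degrees in (ii) is the part that
depends on Karu's hard Lefschetz theorem. An account of all three may be
found in \cite{Braden}.

\section{The Main Theorem}
\label{S_main}

For $k\geq1$ we set
$$D_k\df\binom{k+1}{2}\qquad\mbox{and}\qquad
N_k\df (k+1)!\;k!\,\prod_{i=2}^{k-1}(i!)^{k-i}.$$
Thus $N_1=2$, $N_2=12$, $N_3=288$ and $N_4=69120$.

\begin{theorem}
\label{T_main}
Let $k\geq1$, and let $P$ be a convex polytope of dimension $d\geq D_k$.
\begin{enumerate}
\item[(i)] $P$ has a $k$-face with at most $(k+1)^{D_k}$ vertices.
\item[(ii)] The flag numbers of $P$ satisfy
\begin{equation}
\label{E_main}
f_{[1,d]}(P)\leq N_k\cdot f_{[k+1,d]}(P).
\end{equation}
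In particular, $P$ has a $k$-face with at most $N_k$ flags.
\end{enumerate}
\end{theorem}

We begin by comparing two consecutive face numbers. Convolution turns this
comparison into a rule for moving one element of a blocking set. Each part
of the theorem then follows from an explicit sequence of moves.

For simplicial polytopes, the next statement is the
Gr\"unbaum--Kalai--Sarkaria inequality, whose connection with the hard
Lefschetz theorem is well known \cite{Kalai-diameter,Adiprasito}. We adapt
that argument, with $\sh$ in place of the face ring. For rational cones, a
closely related vanishing theorem for Ishida's complex is due to Kim and
Venkatesh \cite{Kim-Venkatesh}. Comparisons of the face numbers with the
numbers of vertices and facets were obtained from angle sums by Hinman
\cite{Hinman}.

\begin{proposition}
\label{P_step}
Let $Q$ be a polytope of rank $r$, and let $K$ be a nonempty set of faces
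of $Q$ that is closed under taking subfaces. Let $f_i(K)$ be the number of
members of $K$ of rank $i$. If $r/2\leq t\leq r$, then
$$f_t(K)\leq(r-t+1)\cdot f_{t-1}(K).$$
\end{proposition}
\begin{pf}
Let $\sigma\subseteq\Rrr^r$ be the cone over $Q$. The faces of $Q$ of rank
$j$ correspond to the faces of $\sigma$ of dimension $j$. For
$0\leq j\leq t$, let $\Sigma_j$ be the subfan given by the members of $K$
of rank at most $j$. Put $M_j\df\sh(\Sigma_j)$ and $M_{-1}\df0$. A section
over $\Sigma_j$ that vanishes on the cones of dimension less than $j$ may
be chosen independently on each cone of dimension $j$. Together with
Proposition \ref{P_IH}(i), this gives exact sequences of graded $A$-modules
\begin{equation}
\label{E_exact}
0\longrightarrow B_j\longrightarrow M_j\longrightarrow M_{j-1}
\longrightarrow0,\qquad
B_j\df\bigoplus_{\tau\in\Sigma_j,\ \dim\tau=j}\sh(\tau,\partial\tau).
\end{equation}
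For a graded $A$-module $M$, let $T_i(M)$ be the part of degree $t$ of
$\Tor^A_i(M,\Rrr)$. Thus $\dim T_0(M)$ is the number of minimal generators
of $M$ in degree $t$.

First we compute $T_0$ and $T_1$ on the modules $B_j$. Let $\dim\tau=j$. By
Proposition \ref{P_IH}(ii) and (iii), the module $\sh(\tau,\partial\tau)$ is
a direct sum of shifted copies $A_\tau(-e)$ with $e\leq j$, and exactly one
copy has $e=j$. This holds for $j=0$ as well. It follows that
\begin{equation}
\label{E_T0}
\dim T_0(B_t)=f_t(K).
\end{equation}
The Koszul complex shows that $\Tor^A_1(A_\tau(-e),\Rrr)$ is a copy of
$\tau^{\perp}$ placed in degree $e+1$, and $\dim\tau^{\perp}=r-j$. For
$j\leq t-1$ this degree can equal $t$ only if $e=j=t-1$. Hence
$T_1(B_j)=0$ for $j\leq t-2$, while
$\dim T_1(B_{t-1})=(r-t+1)\cdot f_{t-1}(K)$. By (\ref{E_exact}) we have
$\dim T_1(M_j)\leq\dim T_1(B_j)+\dim T_1(M_{j-1})$ for each $j$, and so
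\begin{equation}
\label{E_T1}
\dim T_1(M_{t-1})\leq(r-t+1)\cdot f_{t-1}(K).
\end{equation}

Next, $M_t$ is a quotient of $\sh(\sigma)$ by Proposition \ref{P_IH}(i), and
$\sh(\sigma)$ is generated in degrees less than $r/2$ by Proposition
\ref{P_IH}(ii). Since $t\geq r/2$, we have $T_0(M_t)=0$. The case $j=t$ of
(\ref{E_exact}) therefore gives an exact sequence
$$T_1(M_{t-1})\longrightarrow T_0(B_t)\longrightarrow0.$$
The statement now follows from (\ref{E_T0}) and (\ref{E_T1}).
\end{pf}

For $r=4$ and $t=2$ we recover the fact that a $3$-polytope has at most
three times as many edges as vertices. It is essential for us that the
value $t=r/2$ is allowed, since it gives the case $a=b$ of the following
rule.

\begin{corollary}
\label{C_move}
If $1\leq a\leq b$, then for all sequences $\alpha$ and $\omega$ and all
polytopes of the appropriate rank we have
$$f[\alpha,a,b,\omega]\leq(a+1)\cdot f[\alpha,a+1,b-1,\omega].$$
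\end{corollary}
\begin{pf}
Let $Q$ have rank $r=a+b$. Apply Proposition \ref{P_step} with $t=b$ to the
set of all faces of the dual polytope $Q^{\ast}$. We obtain
$$f_a(Q)=f_b(Q^{\ast})\leq(a+1)\cdot f_{b-1}(Q^{\ast})
=(a+1)\cdot f_{a+1}(Q).$$
This says that $f[a,b]\leq(a+1)\cdot f[a+1,b-1]$, and Lemma \ref{L_conv}
applies.
\end{pf}

\begin{definition}
A {\em move} replaces two adjacent gaps $(a,b)$, where $1\leq a\leq b$, by
$(a+1,b-1)$. Its {\em cost} is $a+1$. The cost of a sequence of moves is
the product of their costs.
\end{definition}

Thus, if $\beta$ can be turned into $\gamma$ at cost $c$, then
$f[\beta]\leq c\cdot f[\gamma]$ for all polytopes. In terms of Proposition
\ref{P_BH}, a move shifts one element of a blocking set to the right, and
the number of blocked flags drops by a factor no larger than the cost.

\begin{example}
\label{Ex_three}
{\em In dimension $6$, deleting zero gaps as they appear, we have the moves
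$$\begin{array}{l}
(1^7)\rightarrow(2,1^5)\rightarrow(2,2,1^3)\rightarrow(3,1^4)
\rightarrow(3,2,1,1)\\[2pt]
\qquad\rightarrow(3,2,2)\rightarrow(3,3,1)\rightarrow(4,2,1).
\end{array}$$
Their cost is $2\cdot2\cdot3\cdot2\cdot2\cdot3\cdot4=576$. So the set
$\{4,6\}$ blocks at least one flag in $576$. A chain $x_4<x_6$ lies in
exactly $2\fl(x_4)$ flags. Hence some $3$-face has at most $288$ flags, that
is, at most $72$ edges.}
\end{example}

The general pattern is as follows.

\begin{lemma}
\label{L_stairs}
For every $k\geq1$, moves lead
\begin{enumerate}
\item[(i)] from $(k,k-1,\ldots,1,1)$ to $(k+1,k-1,k-2,\ldots,1)$, at cost
$(k+1)!$;
\item[(ii)] from $(1^{D_k})$ to $(k,k-1,\ldots,1)$, at cost
$\prod_{i=2}^{k}(i!)^{k+1-i}$;
\item[(iii)] from $(1,k,k-1,\ldots,1)$ to $(k+1,k-1,k-2,\ldots,1)$, at cost
at most $(k+1)^{D_k}$.
\end{enumerate}
\end{lemma}
\begin{pf}
For (i), work from right to left, replacing $(g,g)$ by $(g+1,g-1)$ for
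$g=1,2,\ldots,k$ in turn. Each move but the last creates the pair needed for
the next one.

We prove (ii) by induction, the case $k=1$ being empty. Since
$D_k=D_{k-1}+k$, we may first reach $(k-1,k-2,\ldots,1,1^k)$. Now use (i)
with $g=k-1,k-2,\ldots,1$ in place of $k$, in this order. The step with a
given $g$ raises the gap $g$ to $g+1$, keeps the gaps $g-1,\ldots,1$, and
uses up one of the $k$ final ones. We arrive at $(k,k-1,\ldots,2,1)$. The
additional cost is $\prod_{i=2}^k i!$, as required.

For (iii), let $\gamma_j$, for $1\leq j\leq k+1$, consist of $j$ followed by
the sequence $k,k-1,\ldots,0$ with the term $j-1$ left out. We must pass
from $\gamma_1$ to $\gamma_{k+1}$. For $j\leq k$, the sequence $\gamma_j$
begins with $(j,k,k-1,\ldots,j)$. Replace its first two terms by
$(j+1,k-1)$. Then, working from left to right, replace $(g,g)$ by
$(g+1,g-1)$ for $g=k-1,k-2,\ldots,j$; there are no such moves if $j=k$. The
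initial segment has become $(j+1,k,k-1,\ldots,j+1,j-1)$, so we have reached
$\gamma_{j+1}$ in $k-j+1$ moves. Altogether there are $D_k$ moves, each of
cost at most $k+1$.
\end{pf}

\noindent{\bf Proof of Theorem \ref{T_main}:}
For (i), we may replace $P$ by one of its faces and assume that $d=D_k$. By
Lemma \ref{L_stairs}(iii),
$$f[1,k,k-1,\ldots,1]\leq(k+1)^{D_k}\cdot f[k+1,k-1,\ldots,1].$$
The flag number on the right counts certain chains whose lowest nonempty
member is a $k$-face. The one on the left counts the same chains, each
together with a vertex of that $k$-face. Hence in one of these chains the
$k$-face has at most $(k+1)^{D_k}$ vertices.

For (ii), assume first that $d=D_k$. By Lemma \ref{L_stairs}(ii) and (i),
$$f[1^{d+1}]\leq(k+1)!\,\prod_{i=2}^{k}(i!)^{k+1-i}\cdot
f[k+1,k-1,\ldots,1].$$
An interval of rank $i$ has at least $i!$ maximal chains, and so
$$\prod_{i=1}^{k-1}i!\cdot f[k+1,k-1,\ldots,1]\leq f[k+1,1^{d-k}].$$
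Together these give $f[1^{d+1}]\leq N_k\cdot f[k+1,1^{d-k}]$, which is
(\ref{E_main}). Lemma \ref{L_conv} allows us to append ones to both sides,
so the inequality holds for all $d\geq D_k$. Finally, $f_{[1,d]}(P)$ is the
sum of $\fl(x_{k+1})$ over the chains $x_{k+1}<\cdots<x_{d+1}$, and there
are $f_{[k+1,d]}(P)$ such chains. One of the terms is therefore at most
$N_k$.
\qed\medskip

The partition of the flags shows that small faces are not exceptional.

\begin{corollary}
\label{C_many}
Let $P$ be a polytope of dimension $d\geq D_k$. At least $\fl(P)/(2N_k)$
flags of $P$ pass through a $k$-face having at most $2N_k$ flags.
\end{corollary}
\begin{pf}
By Proposition \ref{P_BH} and (\ref{E_main}), the set $[k+1,d]$ blocks at
least $\fl(P)/N_k$ flags. By the same proposition, it blocks exactly the
fraction $1/\fl(x)$ of the flags through a given $k$-face $x$. So at most
$\fl(P)/(2N_k)$ blocked flags pass through $k$-faces with more than $2N_k$
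flags, and the other blocked flags are of the required kind.
\end{pf}

\begin{example}
{\em The Euler relations alone do not suffice. Let $n$ be even and
$\iv=\{[1,2],[3,4],\ldots,[n-1,n]\}$, and consider the posets $P(n,\iv,N)$
of \cite{Billera-Hetyei}. Their horizontal doubles are Eulerian
\cite{Bayer-Hetyei}. Any three consecutive ranks in $[1,n]$ contain a member
of $\iv$, so every interval of rank at least $4$ has at least $N$ elements,
however large $n$ may be.}
\end{example}

\section{Flags in Dimension Five}
\label{S_five}

In this section we answer B\'ar\'any's question for $d=5$. Only planarity
is needed. The following count is of the kind familiar from Kotzig's
theorem on light edges \cite{Kotzig}.

\begin{lemma}
\label{L_planar}
In a $3$-polytope, at most $4/9$ of the flags contain a vertex of degree at
least $48$. Likewise, at most $4/9$ of the flags contain a $2$-face with at
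least $48$ sides.
\end{lemma}
\begin{pf}
By duality it is enough to prove the first statement. Suppose there are $p$
vertices of degree at least $48$, with degree sum $h$, and $q$ other
vertices, with degree sum $l$. Then $h\geq48p$ and $l\geq3q$. The edges
between the two classes form a simple bipartite planar graph, so there are
at most $2(p+q)$ of them. There are at most $3p$ edges within the first
class. Hence
$$h\leq2(p+q)+6p\leq\frac{h}{6}+\frac{2l}{3}.$$
This gives $5h\leq4l$, or $h\leq\frac49(h+l)$. The number of flags through a
vertex is twice its degree, and the statement follows.
\end{pf}

\begin{theorem}
\label{T_five}
The number of flags of a $5$-polytope is at most $79524$ times its number of
$2$-faces. That is, $f[1^6]\leq79524\cdot f[3,3]$.
\end{theorem}
\begin{pf}
In a flag $x_0<\cdots<x_6$, the $2$-face $x_3$ is a facet of the
$3$-polytope $[\0,x_4]$ and a vertex of the $3$-polytope $[x_2,\1]$. Group
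the flags according to $(x_4,x_5)$ and apply Lemma \ref{L_planar} to
$[\0,x_4]$. We find that $x_3$ has at least $48$ sides in at most $4/9$ of
all flags. Group them according to $(x_1,x_2)$ and apply the lemma to
$[x_2,\1]$. We find that $x_3$ lies in at least $48$ faces of dimension $3$
in at most $4/9$ of all flags.

So in at least $1/9$ of the flags, both $[\0,x_3]$ and $[x_3,\1]$ are
polygons with at most $47$ sides. Such a face $x_3$ lies in at most $94^2$
flags, and $9\cdot94^2=79524$.
\end{pf}

\section{The Threshold Dimension}
\label{S_threshold}

We now ask how soon small faces must appear.

\begin{definition}
Let $\delta(k)$ be the least $d\geq k$ for which there is a constant $c$
such that every $d$-polytope has a $k$-face with at most $c$ vertices.
\end{definition}

By passing to a face, the same constant then works in all higher
dimensions. Theorem \ref{T_main} says that $\delta(k)\leq D_k$.

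\begin{theorem}
\label{T_threshold}
For every $k\geq3$ we have
$$2k-1\leq\delta(k)\leq\binom{k+1}{2}-1.$$
\end{theorem}
\begin{pf}
The lower bound comes from a standard example. A cyclic polytope of
dimension $2k-2$ with $n$ vertices is $(k-1)$-neighborly. Each of its faces
with $k-2$ vertices is therefore covered by $n-k+2$ faces. In the dual
polytope every $k$-face has $n-k+2$ facets, and so its number of vertices
tends to infinity with $n$.

For the upper bound, let $P$ have dimension $D_k-1$, that is, rank $D_k$.
Below, $c_1$, $c_2$ and $c_3$ depend only on $k$. Lemma \ref{L_stairs}(ii)
gives $\fl(P)\leq c_1\cdot f[k,\ldots,3,2,1]$. In rank $6$ we have
$f[3,2,1]\leq f[1^6]\leq79524\cdot f[3,3]$ by Theorem \ref{T_five}, so Lemma
\ref{L_conv} gives $\fl(P)\leq c_2\cdot f[k,\ldots,4,3,3]$. (For $k=3$ the
last sequence is $(3,3)$.) Replacing $(g,g)$ by $(g+1,g-1)$ for
$g=3,\ldots,k$, we obtain
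$$\fl(P)\leq c_3\cdot f[k+1,k-1,k-2,\ldots,2].$$
Each chain counted on the right lies in at least $\fl(x)$ flags, where $x$
is its $k$-face. Hence some $k$-face has at most $c_3$ flags, and so at most
$c_3$ vertices.
\end{pf}

B\'ar\'any's inequality would close the gap between the two bounds.

\begin{proposition}
\label{P_Barany}
Let $k\geq2$. If the number of flags of a $(2k-1)$-polytope is at most a
constant times its number of faces, then the average number of flags of its
$k$-faces is bounded. In particular, $\delta(k)\leq2k-1$.
\end{proposition}
\begin{pf}
In rank $2k$ we have $f_i\leq(i+1)f_{i+1}$ for $1\leq i\leq k$, by Corollary
\ref{C_move}, and $f_i\leq(2k-i+1)f_{i-1}$ for $i\geq k+2$, by Proposition
\ref{P_step}. So every face number is at most a constant times $f_{k+1}$. By
hypothesis the same is then true of $\fl(P)$, which is at least the sum of
$\fl(x)$ over the $k$-faces $x$.
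\end{pf}

For small $k$ the results are as follows.

\begin{description}
\item[$k=2$] Theorem \ref{T_main}(ii) gives a polygon with at most six sides
in dimension $3$, one side more than Euler's formula gives.
\item[$k=3$] We have $\delta(3)=5$. In a $5$-polytope, a $3$-face with $e$
edges lies in $8e$ flags, and $f[3,3]\leq4f[4,2]$. By Theorem \ref{T_five}
the average $3$-face has at most $39762$ edges. From dimension $6$ on, some
$3$-face has at most $72$ edges, hence at most $48$ vertices and at most
$48$ facets.
\item[$k=4$] We have $7\leq\delta(4)\leq9$. From dimension $10$ on, some
$4$-face has at most $69120$ flags, hence at most $2880$ vertices.
\end{description}

We have not proved the stronger conjectures discussed in
\cite{Kalai-faces,MKK}, that every polytope of high dimension has a $k$-face
which is a simplex or a combinatorial cube, or that it has a $k$-simplex as
a quotient. B\'ar\'any's question also remains open for $d\geq6$. It would
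be interesting to know whether $\delta(k)=2k-1$ for all $k$, as is the case
for simple polytopes.

\end{document}
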